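# Two-spinor monopoles and rational obstructions to smoothing bundles of 4-manifolds

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper proves a relation among the rational characteristic classes of smooth bundles of 4-manifolds, and shows that the relation fails for topological bundles.

Gauge theory is known to detect non-smoothable bundles ([KKN], [BK]). In particular, Baraglia and Konno proved that π₁Diff(K3) → π₁Homeo(K3) is not surjective. Their obstruction has order two. As the survey [Ko] records, the existing applications of this kind use only torsion information about the bundle H⁺, together with the rank of the Dirac index. Rational constraints were found in [B1] for definite fibres, and the rational results of [LX] come from configuration space integrals. This leaves the following problem for K3 and other indefinite manifolds.

*Is there a loop of homeomorphisms no power of which is homotopic to a loop of diffeomorphisms?*

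We answer it affirmatively for K3 and for every complete intersection surface with p_g > 0.

Let X be a closed, simply connected, oriented smooth 4-manifold with b⁺ > 1, of Seiberg–Witten simple type and with at least one basic class. Simple type is classical for complex surfaces, and holds in general by [HLW] (see [LQ, Theorem 2.1]). Let Γ be the group of automorphisms of H²(X;ℤ) induced by orientation-preserving diffeomorphisms which fix every basic class. Fix a vertex c of the convex hull of the basic classes.

An oriented bundle π: 𝒳 → B with fibre X is *homologically trivial* if its monodromy on H²(X) is trivial. We write p₁ and e for the classes of its vertical tangent bundle T. Cohomology is rational unless stated otherwise. On a fibre, simple type means that p₁ + 2e = c². Our main result concerns the next term of this identity in a family.

**Theorem A.** *Let 𝒳 be a homologically trivial smooth X-bundle over a closed oriented surface. Let c̃, ñ ∈ H²(𝒳) denote extensions of c and of n ∈ H²(X). Then the linear form*

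$$\beta(n)=\big\langle (p_1+2e-\tilde c^{\,2})\,\tilde n,\ [\mathcal X]\big\rangle$$

*is Γ-invariant.*

The form β does not depend on the extension ñ. Changing c̃ adds a multiple of the invariant form n ↦ c·n.

**Theorem B.** *The cokernel of π₁Diff(X) → π₁Homeo(X) has rank at least b₂(X) − dim H²(X)^Γ. The rank is at least 22 for K3, and at least b₂ − 1 for every complete intersection surface with p_g > 0.*

The tautological ring is generated by the classes π_*(eⁱp₁ʲ). For K3 it is finitely generated [RW] and non-trivial [GKT].

**Theorem C.** *For every homologically trivial smooth K3 bundle, over any CW complex B, there is a class a ∈ H⁴(B) with p₁ + 2e = π\*a. All tautological classes of the bundle lie in ℚ[a]. The tautological ring of K3, as a subring of H\*(BDiff⁺(K3)), has Krull dimension at most one.*

We do not decide whether a can be non-zero.

The proof uses a circle action on a moduli space of non-abelian monopoles whose fixed points are abelian. This method is due to Okonek–Teleman [OT], Teleman [T] and Pidstrigach–Tyurin [PT], and was developed by Feehan–Leness [FL]. We take the group U(2) and two spinors, a gauge-theoretic counterpart of a Quot scheme (compare [BDW]).

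There are two difficulties. First, the moment map is not proper. A large twisting term, as in [Ta], isolates a compact part of the moduli space whose only fixed points are pairs of Seiberg–Witten monopoles. Second, there are fixed points in the lower Uhlenbeck levels. We show without gluing that their contribution depends linearly on a homology class. This is an analogue of the multiplicity conjecture of [FKLM]. I have not seen the proof in [HLW], and claim no priority for any part of the method which may also occur there.

The first part of the paper contains the gauge theory. The second part proves the three theorems and ends with an example.

## 1. U(2)-monopoles with two spinors

### 1.1 The equations and their reductions

Let 𝒳 → B be as in Theorem A, with B connected, and fix n ∈ H²(X;ℤ). The Serre spectral sequence degenerates, so every integral class on X extends to 𝒳. An extension of c reduces to w₂(T) up to a class from H²(B;ℤ/2), and this class lifts to ℤ.

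We can therefore fix a Spin^c structure on T, with spinor bundles W^±, whose Chern class c̃ extends c. We also fix a Hermitian line bundle N with c₁(N) = ñ, and put N₁ = ℂ and N₂ = N.

A *background* on a fibre consists of a metric, unitary connections on det W⁺ and N, and a section η of the bundle Herm₀(W⁺) of trace-free Hermitian endomorphisms. With the usual identification of spinors for different metrics, backgrounds form a convex set.

A *configuration of level* ℓ ≥ 0 on a fibre is a pair (A,Ψ). Here A is a unitary connection on a rank 2 bundle E with

$$c_1(E)=n,\qquad c_2(E)=-\ell,$$

and Ψ = (Ψ₁,Ψ₂), where Ψᵢ is a section of W⁺⊗E⊗Nᵢ⁻¹. Let μ(Ψ) be the projection of Ψ₁Ψ₁\* + Ψ₂Ψ₂\* to Herm₀(W⁺)⊗Herm(E). Writing ρ for Clifford multiplication, we study the equations

$$D_A\Psi=0,\qquad \rho(F_A^+)=\mu(\Psi)-\eta\otimes 1_E \tag{1}$$

modulo all unitary automorphisms of E. The Weitzenböck formula reads

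$$\|D_A\Psi\|^2=\|\nabla_A\Psi\|^2+\int\langle\rho(F_A^+),\mu(\Psi)\rangle+\int\langle R\Psi,\Psi\rangle, \tag{2}$$

where R depends only on the background. Unmarked norms are L² norms.

Simple type gives k := (c² − σ(X))/8 = (1+b⁺)/2. So the real index of (1) on a fibre is

$$2(4k+n^2+2\ell)+(-8\ell-2n^2-8k)=-4\ell .$$

**Definition 1.1.1.** A configuration is *non-degenerate* if the section Ψ₁∧Ψ₂ of W⁺⊗W⁺⊗det E⊗N⁻¹ is not identically zero.

The gauge group acts freely on non-degenerate configurations. The circle acts by (Ψ₁,Ψ₂) ↦ (Ψ₁,ζΨ₂). If some ζ ≠ 1 fixes a non-degenerate class, the compensating gauge transformation is parallel and has two distinct eigenvalues. Hence

$$E=L_1\oplus L_2,\qquad A=A_1\oplus A_2,\qquad \Psi_i\in\Gamma(W^+\otimes L_i\otimes N_i^{-1}),$$

and the whole circle fixes the class. We call such a configuration a *reduction of type* z = c₁(L₁). Its level is z² − z·n.

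On reductions, (1) is a pair of perturbed Seiberg–Witten equations for the classes c+2z and c−2z. Their total index is 2z².

Let 𝒞(c′) → B be the space of gauge classes of abelian configurations of class c′ with non-zero spinor. Its fibres have the homotopy type of ℂP^∞. The reductions of type z form an open subset

$$\mathcal B_z\subset \mathcal C(c+2z)\times_B\mathcal C(c-2z).$$

This inclusion is a weak equivalence. Indeed, on the complement one of the two spinors vanishes at each of m prescribed points. This is a condition of codimension 4m, for every m.

**Orientations.** We orient the determinant line of the equations for reductions by using the same homology orientation in both factors. The result does not depend on that homology orientation.

The determinant line of the full equations is orientable over the connected space of level 0 configurations on a fibre [D]. We orient it along ℬ₀, by the preceding rule and the complex structure which the circle defines in the normal directions. These conventions are continuous over B and natural under diffeomorphisms.

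### 1.2 Perturbations

Fix p > 4 and a point b₀ ∈ B. Fix also a finite atlas of local trivialisations of (𝒳, W^±, N), such that a neighbourhood of b₀ meets only one chart. A *parameter manifold* S is B×ℝ^{2m} or {b₀}×ℝ^{2m}, of dimension at least 2. We pull 𝒳 back to S.

Configurations (s_j,A_j,Ψ_j) *converge weakly* to (s,A,Ψ), possibly of another level, if s_j → s and there is a finite set Σ ⊂ X such that, after bundle isomorphisms over X∖Σ, they converge weakly in W^{1,p}_loc(X∖Σ).

**Definition 1.2.1.** A *perturbation* P assigns to each configuration over S, of any level, a section of the target bundle of (1). It must be equivariant for the gauge group and the circle, and must satisfy the following conditions.

1. In each chart, and for each k ≥ 1, it is a smooth map from W^{k,p} configurations to W^{k,p} sections.
2. It is pointwise bounded, uniformly over compact subsets of S.
3. Along a weakly convergent sequence, its values converge uniformly on compact subsets of X∖Σ to its value at the limit.

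A *family of equations* over S is a smooth family of backgrounds together with a perturbation, which is added to the right-hand sides of (1).

Perturbations do not change the index, and solutions are smooth in a suitable gauge. Families of equations can be patched by partitions of unity on S. Non-local perturbations with similar properties are used in [Kr]. We construct ours from a resolvent.

Fix a reference metric on T, and put Ψ̂ᵢ = Ψᵢ(1+|Ψᵢ|²)^{-1/2}. For a smooth section f of (W⁺⊗Nᵢ⁻¹)\* over 𝒳, define a section of E by

$$\sigma_f=(1+\nabla_A^*\nabla_A)^{-1}f(\hat\Psi_i).$$

It has weight i−1 under the circle. The maximum principle and integration by parts bound sup|σ_f| and ‖∇_Aσ_f‖ in terms of f alone.

Along a weakly convergent sequence, σ_f converges in C¹_loc(X∖Σ). Indeed, interior estimates give convergent subsequences. Any limit is bounded, has finite Dirichlet energy, and solves the limiting resolvent equation off Σ. Points have zero capacity, so it solves that equation on X, where the solution is unique.

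**Lemma 1.2.2.** *At a smooth non-degenerate configuration, the sections σ_f span every fibre of E.*

*Proof.* Suppose that v ∈ E_x is orthogonal to all σ_f(x). Let G be the Green section of 1+∇_A\*∇_A with source v at x. Then ∫⟨f(Ψ̂ᵢ),G⟩ = 0 for all f and i. So G vanishes on the open set where Ψ₁∧Ψ₂ ≠ 0. By Aronszajn's unique continuation theorem it vanishes on X∖{x}. Hence v = 0. ∎

Consider the gauge-invariant functions

$$\int h\langle\sigma_f,\sigma_g\rangle,\qquad \int\langle\nabla_{A,V}\sigma_f,\sigma_g\rangle,\qquad \int\langle f(\hat\Psi_i),\sigma_g\rangle .$$

Here f and g, the function h and the vertical vector field V run through countable dense sets. Enumerate these functions as ν₁, ν₂, …. They have weights 0 or ±1, and the bounds above make them continuous under weak convergence.

On a given fibre of 𝒳, they separate the smooth non-degenerate classes of all levels. Indeed, if they agree on two configurations, Lemma 1.2.2 shows that σ_f ↦ σ′_f defines a unitary isomorphism carrying (A,Ψ) to (A′,Ψ′). In particular, at a non-degenerate class which is not fixed, some ν_j of non-zero weight does not vanish.

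A *basic perturbation* is a term

$$\varphi\,\Theta\otimes\sigma_f\sigma_g^*+\text{adjoint}\qquad\text{or}\qquad \varphi\,\Theta'\otimes\sigma_f$$

in the curvature equation or the i-th Dirac equation respectively. The coefficients Θ and Θ′ are smooth sections of End₀(W⁺) and W⁻⊗Nᵢ⁻¹ over the family. The factor φ is 1, or ν_j/(1+|ν_j|²), or its conjugate, with the weight required for equivariance. These terms satisfy Definition 1.2.1.

By Lemma 1.2.2, sums of basic perturbations take any prescribed smooth value at a smooth non-degenerate configuration which is not fixed. At a smooth reduction they take any prescribed smooth value in the fixed part of the target.

We call a family *regular* if the non-degenerate non-fixed solutions are cut out transversally in every level, and the reductions are cut out transversally within the fixed locus. In both conditions the parameter s is a variable.

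**Lemma 1.2.3.** *A family can be made regular by an arbitrarily small perturbation. If its restriction to a closed submanifold of S is regular, that restriction can be kept.*

*Proof.* Take countably many basic perturbations P_j with compactly supported, dense coefficients. Their derivatives are bounded on bounded sets. So, for ε_j decreasing fast enough, ∑t_jε_jP_j is a perturbation depending smoothly on t ∈ ℓ¹. The values of the P_j span dense subspaces of the relevant targets, and the Sard–Smale theorem applies. For the relative statement, multiply the P_j by a function vanishing exactly on the submanifold. ∎

### 1.3 Compactness

**Proposition 1.3.1.** *Consider a sequence of solutions with s_j in a compact set and ‖Ψ_j‖ bounded. A subsequence has constant level ℓ and converges weakly to a solution of level ℓ′ ≥ ℓ, with ‖Ψ_j‖ → ‖Ψ‖. If ℓ′ = ℓ, it converges in W^{1,p} modulo gauge. The same holds if further perturbations tending uniformly to zero are added along the sequence.*

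*Proof.* The equations give |D_AΨ| ≤ C and ⟨ρ(F_A⁺),μ(Ψ)⟩ ≥ −C. Apply (2) to |Ψ|^mΨ, for an integer m ≥ 0, and put u = |Ψ|^{m+1}. Kato's inequality gives

$$\|du\|^2\le\Big\|\tfrac{m}{m+1}|du|+C|\Psi|^m\Big\|^2+C(1+\|u\|^2).$$

Hence ‖du‖² ≤ C_m(1+‖u‖²). Iterating the embedding W^{1,2} ⊂ L⁴ bounds Ψ, and therefore F_A⁺, in every L^q with q < ∞. The identity

$$\|F_A^-\|^2=\|F_A^+\|^2-8\pi^2(\ell+n^2/2) \tag{3}$$

then bounds the energy and the level.

Pass to a subsequence for which the energy concentrates only on a finite set Σ. Away from Σ, Uhlenbeck's Coulomb gauges [U1] and the elliptic estimates for d\*+d⁺ and D_A give local W^{1,p} bounds. They yield a weak limit on X∖Σ.

The limiting connection has finite energy, so it extends to a W^{1,2} connection on a bundle over X [U2]. In Coulomb gauge it is of class W^{1,p}, because F⁺ ∈ L^p. The spinor has finite Dirichlet energy and D_AΨ is bounded, so it too extends in W^{1,p}. Condition 3 of Definition 1.2.1 shows that the limit is a solution.

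The L^q bounds imply convergence of ‖Ψ_j‖ and ‖F⁺_{A_j}‖. Lower semicontinuity in (3) then gives ℓ′ ≥ ℓ. If equality holds, no energy is lost and we may take Σ empty. Elliptic estimates in Coulomb gauge relative to the limit give strong convergence. ∎

Map the solutions of all levels to a countable product of metric spaces by

$$s,\qquad \|\Psi\|^2,\qquad \int|\hat\Psi_1\wedge\hat\Psi_2|^2,\qquad \nu_1,\ \nu_2,\ \dots$$

The image is locally compact by Proposition 1.3.1. The set Y of non-degenerate solution classes maps bijectively to an open subset of the image, and we give it this topology.

Thus Y is a locally compact separable metrisable space with a semi-free circle action. Each level has its usual topology, and level 0 is open. The positions of the bubbles are not recorded.

Write F = ⊔F_z for the fixed set, divided by type. Each F_z is open and closed in F, since an energy bound allows only finitely many z, and abelian connections do not bubble.

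### 1.4 The contribution of a reduction

Consider a regular family over S, and put d = dim S. Then F_z is an oriented manifold of dimension d+2z².

The level ℓ part of Y\* = (Y∖F)/S¹ is a manifold of dimension d−1−4ℓ. So Y\* contains an open oriented (d−1)-manifold whose complement has covering dimension at most d−5. Integration therefore defines a map H_c^{d−1}(Y\*) → ℚ, where H_c is Alexander–Spanier cohomology with compact supports.

Using Poincaré duality and the coboundary of the pair (Y/S¹, F), we obtain

$$\lambda_z^S:\ H_{2z^2+2}(F_z)=H_c^{d-2}(F_z)\xrightarrow{\ \delta\ }H_c^{d-1}(Y^*)\longrightarrow\mathbb Q . \tag{4}$$

For d = 2, this is the signed count of the ends of the 1-manifold Y\* at a compact component of F_z.

**Proposition 1.4.1.** *There is a unique linear form λ_z on H_{2z²+2}(ℬ_z) which induces λ_z^S for every regular family, whatever its backgrounds and perturbation.*

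*Proof.* **Step 1: restriction.** Let S ⊂ S′ be a closed submanifold with trivial normal bundle of even rank. Suppose that a family over S′ and its restriction to S are both regular. We claim that λ_z^{S′}∘i_* = λ_z^S.

The construction (4) commutes with restriction to open sets. We may therefore assume S′ = S×D for a disc D, with projection q to D. Let α ∈ H_c^{d−2}(F_z(S)). By continuity of the cohomology theory, α extends to a compactly supported class α′ on the part of F_z(S′) over a small closed disc.

Let τ be a Thom class supported inside that disc. By transversality, q\*τ ∪ α′ is dual to the push-forward of the dual of α. Its coboundary is q\*τ ∪ δα′.

By the dimension bound, δα comes from a class with compact support in level 0. By continuity, the same holds for δα′ after shrinking the disc. The Thom formula on the level 0 manifold now gives ∫q\*τ ∪ δα′ = ∫δα, as claimed.

**Step 2: relations.** Suppose that classes ξᵢ, in finitely many regular families over manifolds Sᵢ, have images with sum zero in H_*(ℬ_z). We must prove that ∑λ_z^{Sᵢ}(ξᵢ) = 0.

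Rational homology equals rational framed bordism. After multiplying by an integer, we may therefore represent the ξᵢ by closed manifolds Zᵢ → F_z(Sᵢ) whose union bounds a compact oriented manifold x: Z → ℬ_z. We may take x to be a smooth family of smooth configurations.

By Step 1 we can multiply Sᵢ by a Euclidean space, and so assume that Zᵢ embeds in Sᵢ. Place the Sᵢ disjointly in S′ = B×ℝ^{2m}, using affine subspaces of ℝ^{2m}. For m large, embed Z in S′ over its given map to B, so that it meets ⊔Sᵢ cleanly and only along ∂Z. Extend the families of equations to S′.

The configuration x(y) solves the equation with parameter y ∈ Z up to a smooth error. This error lies in the fixed part of the target and vanishes for y ∈ ∂Z. Since Z is compact, finitely many σ_f span L₁ and L₂ for all y. So the error is the value of a finite sum of basic perturbations with φ = 1, whose coefficients are smooth on Z and zero on ∂Z.

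Extend these coefficients to S′ so that they vanish on the Sᵢ, and use them to cancel the error. Now Z lies in the space of reductions solving the equations.

Add an even number of parameters, multiplying further basic perturbations, to make the equations for reductions transverse along Z. Then apply Lemma 1.2.3 relative to ⊔Sᵢ. By the implicit function theorem, Z persists with unchanged boundary. Thus ∑ξᵢ maps to zero in the homology of F_z for a regular family containing all the Sᵢ. Step 1 gives the required relation.

**Step 3: generators.** The same construction with Z closed shows that every class in H_{2z²+2}(ℬ_z) comes from a regular family. A class from the fibre over b₀ comes from a family over {b₀}×ℝ^{2m} with constant background. ∎

The fibre of ℬ_z over b₀ is weakly equivalent to ℂP^∞×ℂP^∞, by the two base point classes. Let λ_{z,n} be the restriction of λ_z to H_{2z²+2}(ℂP^∞×ℂP^∞). Put λ_{z,n} = 0 when z² − z·n < 0.

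**Corollary 1.4.2.** *If γ ∈ Γ and γz = z, then λ_{z,γn} = λ_{z,n}.*

*Proof.* Compute λ_{z,n} with a family over {b₀}×ℝ^{2m}, as in Step 3. Pulling it back by a diffeomorphism inducing γ gives a regular family for γn. This preserves the type z, the orientations and the base point classes. ∎

### 1.5 Large twisting terms

Fix fibrewise metrics and background connections over B. Let ω_b be the harmonic self-dual projection of a fixed class of positive square. It is non-zero and smooth in b.

Put w = ρ(iω), and let ±τ, with τ ≥ 0, be the eigenvalues of w. We take η = rw.

**Proposition 1.5.1.** *Let Λ > 7 max_b ∫τ. For r sufficiently large, every solution of (1), of any level, with ‖Ψ‖² ≤ Λr is non-degenerate and satisfies ‖Ψ‖² < Λr.*

*Proof.* Insert μ(Ψ) = ρ(F_A⁺) + rw⊗1 in (2). Since ω is closed, ∫⟨ρ(F_A⁺), w⊗1⟩ is a constant multiple of n·[ω]. Hence

$$\|\nabla_A\Psi\|^2+\|\mu(\Psi)-rw\otimes1\|^2\le C(r+\|\Psi\|^2)\le C'r. \tag{5}$$

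Let G be the set where τ > 0 and the operator norm of μ(Ψ) − rw⊗1 is at most rτ/2. At a point of G, diagonalise w and write Ψ = (α,α′) with α, α′ ∈ Hom(ℂ²,E). Then

$$r\tau\le\alpha\alpha^*-\alpha'\alpha'^*\le3r\tau,\qquad |\alpha\alpha'^*|_{\rm op}\le r\tau/2 .$$

So α is invertible and |α⁻¹|_op ≤ (rτ)^{-1/2}. It follows that |α′|²_op ≤ rτ/4. Therefore

$$\Psi_1\wedge\Psi_2\ne0\quad\text{and}\quad|\Psi|^2\le7r\tau\qquad\text{on }G .$$

By (5), the integral of τ² over X∖G is O(1/r). The zero set of a non-zero harmonic form has measure zero, and B is compact. Hence vol(X∖G) → 0 uniformly as r → ∞. In particular G is non-empty, so the solution is non-degenerate.

Finally, (5) and the Sobolev inequality give ‖Ψ‖²_{L⁴} = O(r). Thus

$$\|\Psi\|^2\le7r\int\tau+\operatorname{vol}(X\setminus G)^{1/2}\,\|\Psi\|_{L^4}^2=7r\int\tau+o(r)<\Lambda r .\qquad∎$$

## 2. Characteristic classes of smooth bundles

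### 2.1 The main relation

The maximum principle for the abelian equations gives |Ψᵢ|² ≤ Cr for every split solution of (1), degenerate or not. Choose Λ so large that all split solutions satisfy ‖Ψ‖² ≤ Λr. Then choose r as in Proposition 1.5.1.

Make the family over S = B regular by a small perturbation. By Propositions 1.3.1 and 1.5.1, the set

$$Y'=\{\|\Psi\|^2\le\Lambda r\}\subset Y$$

is compact and open. Let ξ_z ∈ H_*(ℬ_z) be the class of the closed manifold F_z ∩ Y′.

The characteristic function of Y′ lies in H_c⁰(Y/S¹), so its restriction to F has zero coboundary. This gives the finite relation

$$\sum_z\lambda_z(\xi_z)=0. \tag{6}$$

Let 𝒵 be the finite set of z ≠ 0 such that c+2z or c−2z is basic. Every element of 𝒵 is fixed by Γ.

**Lemma 2.1.1.** *For z ∉ 𝒵∪{0} we have ξ_z = 0. For z ∈ 𝒵 and r large, ξ_z is the image of a class ξ′_z ∈ H_*(ℂP^∞×ℂP^∞) which does not depend on n.*

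*Proof.* The unperturbed split solutions of type z form a compact subset of ℬ_z. All small regular perturbations of their equations give the same homology class. We may therefore compute ξ_z by perturbing the two Seiberg–Witten equations separately with generic self-dual forms. Since b⁺ ≥ 3 > dim B, no reducibles occur. Hence

$$\xi_z=m(c+2z)\times_B m(c-2z), \tag{7}$$

where m(c′) ∈ H_*(𝒞(c′)) is the class of the parametrised moduli space. It depends only on a chamber [LL].

The class m(c′) has even degree, and its intersection with a fibre gives the ordinary Seiberg–Witten invariant. If c′ is not basic, the Serre spectral sequence therefore shows that m(c′) comes from a fibre. If neither of c±2z is basic, we place the two cycles in different fibres and get ξ_z = 0.

Because c is a vertex, c+2z and c−2z are not both basic when z ≠ 0. If, say, c+2z is basic, then (7) is the image of the fibre class SW(c+2z)·[pt]×m(c−2z).

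For the finitely many z ∈ 𝒵∪{0} and r large, the term rω dominates the other harmonic terms in both curvature equations. The chamber is then the one defined by ω, independently of n. ∎

**Lemma 2.1.2.** *There are a universal sign ε and a number θ, independent of n, such that*

$$\lambda_0(\xi_0)=\frac{\varepsilon}{4}\,SW(c)^2\,\big(\beta(n)-4\theta\,c\cdot n\big).$$

*Proof.* The closed surface F′ = F₀ ∩ Y′ lies in level 0. The normal part of the linearised equations is a family of complex Fredholm operators of index zero, on which the circle acts with weight one. Let 𝒩 be its index bundle.

Equivariant finite-dimensional reduction gives complex bundles V₀, V₁ over F′, of the same rank j, with V₀ − V₁ = 𝒩. It identifies a neighbourhood of F′ in Y with the zero set of an equivariant map from a disc bundle in V₀ to V₁.

On a small sphere bundle this map defines a section of V₁⊗𝒪(1) over ℙ(V₀). The coboundary in (4) counts its zeros. So, up to a universal sign,

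$$\lambda_0(\xi_0)=\langle c_j(V_1\otimes\mathcal O(1)),[\mathbb P(V_0)]\rangle=\langle c_1(V_1)-c_1(V_0),[F']\rangle=-\langle c_1(\mathcal N),\xi_0\rangle .$$

The universal line bundles have Chern classes x₁ and ñ+x₂. Here x₁ and x₂ are the two pull-backs of one class x ∈ H²(𝒞(c)).

The circle action is compensated by the gauge transformation diag(1,ζ⁻¹). The directions of weight one are therefore:

- the L₁-component of Ψ₂;
- the conjugate of the L₂-component of Ψ₁;
- the 1-forms with values in L₁L₂⁻¹.

The complexified operator d\*+d⁺ has the symbol of the negative Dirac operator twisted by the positive spinors. The Chern character of the positive spinors is 2cosh(y/2), where y² = p₁(Λ⁺) = p₁+2e. The families index theorem gives

$$\operatorname{ch}\mathcal N=\pi_*\Big[\hat A(T)\,e^{-\tilde n}\Big(e^{\tilde c/2+x_1}+e^{-\tilde c/2-x_2}-2\cosh(y/2)\,e^{x_1-x_2}\Big)\Big]. \tag{8}$$

Let u be the positive generator of H²(B), and put θ = ⟨x,m(c)⟩/SW(c). By (7),

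$$\langle u,\xi_0\rangle=SW(c)^2,\qquad\langle x_1,\xi_0\rangle=\langle x_2,\xi_0\rangle=\theta\,SW(c)^2 .$$

To evaluate c₁(𝒩) we may therefore substitute x₁ = x₂ = θu in (8). With ĉ = c̃+2θu, the inner bracket becomes

$$2\cosh(\hat c/2)-2\cosh(y/2)=\tfrac14(\hat c^2-y^2)+\text{terms of degree}\ge8 .$$

Consequently

$$\langle c_1(\mathcal N),\xi_0\rangle=\tfrac14SW(c)^2\,\langle\tilde n(y^2-\hat c^2),[\mathcal X]\rangle=\tfrac14SW(c)^2\big(\beta(n)-4\theta\,c\cdot n\big).\qquad∎$$

**Proof of Theorem A.** By (6) and the two lemmas, for every integral class n,

$$\frac{\varepsilon}{4}SW(c)^2\big(\beta(n)-4\theta\,c\cdot n\big)=-\sum_{z\in\mathcal Z}\lambda_{z,n}(\xi'_z).$$

By Corollary 1.4.2, the right side is unchanged when n is replaced by γn with γ ∈ Γ. So is c·n. Since SW(c) ≠ 0, we obtain β(γn) = β(n). ∎

### 2.2 Non-smoothable loops

Let 𝒳 → S² be a topological X-bundle. Its cohomology is a free module over H\*(S²). Write t(ñ)u for the trace of multiplication by ñ on this module.

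For a smooth bundle, t(ñ) = ⟨e ñ,[𝒳]⟩, because e is the restriction of the fibrewise diagonal class (see [RW]). Thus the formula

$$\beta(n)=\langle(p_1-\tilde c^{\,2})\tilde n,[\mathcal X]\rangle+2t(\tilde n)$$

extends β to topological bundles, using the topological invariance of p₁.

Naturality under the pinch map S² → S²∨S² shows that β defines a homomorphism

$$\bar\beta:\ \pi_1\mathrm{Homeo}(X)\longrightarrow H^2(X)^*/(H^2(X)^*)^\Gamma .$$

By Theorem A it vanishes on the image of π₁Diff(X).

**Proposition 2.2.1.** *The image of β̄ spans its target.*

*Proof.* Consider the smooth surgery sequence of X×D² relative to its boundary. Rationally, the first Pontryagin class identifies the group of normal invariants with

$$H^4(X\times D^2,\ X\times S^1)=H^2(X).$$

The surgery obstruction group is L₆(ℤ) = ℤ/2. So, for all b in a full lattice in H²(X), there is a homotopy equivalence V → X×D² which is a diffeomorphism on the boundary and changes p₁ by b.

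Attach X×D² to V. We obtain a closed manifold M and a homotopy equivalence h: M → X×S², with

$$p_1(M)=h^*(p_1(X)\times1+b\times u).$$

Write D² = I×I. The relative h-cobordism theorem in dimension six identifies V with X×I×I. Hence M is obtained from X×S² by cutting along X×I and regluing by a diffeomorphism Φ of X×I which fixes the boundary.

By the theorem of Perron and Quinn ([P], [Q], with the corrections in [GGHKP]), every topological pseudo-isotopy of X is isotopic to the identity through pseudo-isotopies. Restricting such an isotopy of Φ to X×{1} gives a loop in Homeo(X). Moreover Φ is isotopic, relative to the boundary, to the trace of this loop, suitably oriented.

So M is homeomorphic to the total space of a topological X-bundle over S², and h\*u is its fibre class. Take ñ = h\*(n×1) and c̃ = h\*(c×1). Then c̃²ñ = 0 and t(ñ) = 0. Therefore β(n) = b·n. ∎

**Proof of Theorem B.** The general bound follows from Proposition 2.2.1 and the vanishing of β̄ on smooth loops.

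For K3 the only basic class is 0, and Γ has finite index in the orthogonal group [M]. Thus H²(X)^Γ = 0.

Every other complete intersection with p_g > 0 is simply connected and has ample canonical class K. Its basic classes are ±K. The reflections in vanishing cycles belong to Γ, and these cycles span K^⊥. Thus H²(X)^Γ = ℚK. ∎

### 2.3 K3 bundles

**Proof of Theorem C.** We may assume B connected. Since π_*e = 24, the map π\* is injective, so H²(X) survives in the Serre spectral sequence. By Leray–Hirsch, H\*(𝒳) is free over H\*(B) on 1, e and extensions ñ₁,…,ñ₂₂ of a basis of H²(X).

The class p₁+2e vanishes on the fibre. So

$$p_1+2e=\pi^*a+\sum_i\pi^*b_i\;\tilde n_i,\qquad b_i\in H^2(B).$$

Pull the bundle back to any closed oriented surface. There β = 0, by Theorem A and the absence of Γ-invariant classes. The intersection form is non-degenerate, so every bᵢ vanishes on that surface. Hence bᵢ = 0.

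Put κ_j = π_*(e^j). Since p₁ = π\*a − 2e, it remains to prove that κ_j ∈ ℚ[a].

The monodromy is trivial, so the families signature theorem gives π_*L_j(T) = 0 for j ≥ 2. Write L_j(T) as a polynomial in e and p₁+2e. To find the coefficient of e^j, take formal roots x and −x. Up to sign, it is the coefficient of x^{2j} in x²coth²x. For j ≥ 2 this equals

$$-\frac{(2j-1)\,2^{2j}B_{2j}}{(2j)!}\ne0,$$

where B_{2j} is a Bernoulli number. By induction, κ_j is a rational multiple of a^{j−1}. For instance,

$$\pi_*(e^2)=-32a,\qquad \pi_*(p_1e)=88a.$$

Finally, let TDiff(K3) be the kernel of Diff⁺(K3) → Γ. The arithmetic group Γ has finite rational cohomological dimension. By the multiplicative Serre filtration over BΓ, the kernel of

$$H^*(B\mathrm{Diff}^+(K3))\longrightarrow H^*(B\mathrm{TDiff}(K3))$$

is a nilpotent ideal. Modulo this ideal, the tautological ring is generated by π_*(e²). Its Krull dimension is therefore at most one. ∎

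**Example.** Let C ⊂ K3 be an embedded sphere of square −2, with class δ. Rotation of its normal discs restricts, on the boundary SO(3), to multiplication by a circle subgroup. Traversed twice, this circle contracts in SO(3). So the double rotation can be cut off to give a loop in Diff(K3).

The resulting bundle contains C×S², with normal Euler class −2v±2u, where v generates H²(C). On this submanifold p₁ = ∓8uv and e = ±4uv, in agreement with Theorem C.

For suitable extensions, the cubic form of the total space is ñ³ = ±(δ·n)³. The orbit Γδ is Zariski dense in the quadric δ² = −2, so these cubes span all cubic forms. Hence every rational cubic form has a non-zero multiple realised by a smooth K3 bundle over S².

For smooth bundles, the cubic form determines the Pontryagin class by ⟨p₁ñ,[𝒳]⟩ = −2t(ñ). For topological bundles, the construction in Proposition 2.2.1 shows that the two can be prescribed independently, up to a common multiple.
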